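\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\bV}{\mathbf V}
\newcommand{\bn}{\mathbf n}
\newcommand{\oO}{\overline\Omega}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Per}{Per}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[The free boundary Allen--Cahn equation]{The stable De Giorgi conjecture for the free boundary Allen--Cahn equation up to dimension seven}
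\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Global classical stable solutions of the free boundary Allen--Cahn equation in $\R^n$ are shown to be one-dimensional for all $n\le7$, with no assumption on their energy or curvature. It follows that De Giorgi's conjecture holds for this equation in all dimensions $n\le 8$, with no assumption on the limits at infinity. Both ranges of dimensions are optimal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Replacing the double-well potential of the Allen--Cahn energy by an indicator function gives the functional
\[
\int\bigl(|\nabla u|^2+\mathbf 1_{\{|u|<1\}}\bigr)\,dx,\qquad u:\R^n\to[-1,1].
\]
Its Euler--Lagrange equation is the \emph{free boundary Allen--Cahn equation}
\begin{equation}\label{eq:FBAC}
\Delta u=0\quad\text{in }\Omega:=\{|u|<1\},\qquad |\nabla u|=1\quad\text{on }\partial\Omega .
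\end{equation}
At small scales this is the one-phase Bernoulli problem. At large scales the layer $\Omega$ behaves like a minimal hypersurface of thickness two. The model has been studied since the work of Caffarelli and C\'ordoba \cite{CC95,CC06}. De Giorgi's conjecture predicts that its monotone solutions are one-dimensional for $n\le8$, and the stable version of the conjecture predicts the same for stable solutions when $n\le7$.

Minimizers were treated by Valdinoci \cite{Val06}, by Savin's method. For stable solutions, Chan, Fern\'andez-Real, Figalli and Serra \cite{CFFS} settled the case $n=3$, and deduced the monotone conjecture for $n=4$. The first step of their proof is the classification of stable solutions of the Bernoulli problem in $\R^3$. That step has since been extended to $\R^4$ by Fern\'andez-Real and Serra \cite{FRS}, and to $\R^5$ and $\R^6$ by Long and Zhou \cite{LZ}. To our knowledge, the stable conjecture for \eqref{eq:FBAC} itself was open for $4\le n\le7$, and the monotone one for $5\le n\le8$. We prove all these cases.

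\begin{thm}[Stable solutions]\label{thm:stable}
Let $n\le7$, and let $u$ be a global classical stable solution of \eqref{eq:FBAC} in $\R^n$. Then $D^2u\equiv0$ in $\Omega$. Hence $u$ is one-dimensional, and $\Omega$ is a union of parallel slabs of width two.
\end{thm}

\begin{thm}[Monotone solutions]\label{thm:monotone}
Let $n\le8$, and let $u$ be a global classical solution of \eqref{eq:FBAC} in $\R^n$ with $\partial_nu>0$ in $\Omega$. Then $u(x)=\max\{-1,\min\{1,e\cdot x-b\}\}$ for some unit vector $e$ and some $b\in\R$.
\end{thm}

\begin{remark}
The dimensions are optimal. Liu, Wang and Wei \cite{LWW} found non-flat minimizers in $\R^8$, and Kamburov \cite{Kam13} found non-flat monotone solutions in $\R^9$.
\end{remark}

\subsection{Relation to previous work and new ingredients}

For the smooth quartic equation $\Delta u=u^3-u$, stable solutions were recently classified in $\R^3$ in \cite{CFFFS,LLW}, and then up to $\R^7$ in \cite{OAI}. There, neighboring layers interact, and \cite{OAI} shows that a stable solution has energy $O(R^{n-1})$ in $B_R$. In \eqref{eq:FBAC} distinct layers do not interact. Any stack of parallel slabs is stable, and the energy of a stable solution can be of order $R^n$. We must therefore rule out curved layers in the presence of arbitrarily many flat ones, to which they may be joined by small necks.

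The proof has three main ingredients.

The first is a tilt function which is an exact, strict subsolution of the linearized problem (Lemma~\ref{lem:tilt}). It modifies the test function of the tangential stability inequality in \cite{FRS} so that the full Hessian is controlled, as in Schoen's inequality for minimal hypersurfaces \cite{SS81}. Bellettini's iteration \cite{Bel25} then gives an $\eps$-regularity theorem for any number of layers.

The second is a bound for the Hessian energy, valid in every dimension, which replaces the missing energy bound (Proposition~\ref{prop:selection}). It comes from comparing the tilt with the gap between consecutive layers. To choose the direction from which the tilt is measured we use a two-point maximum principle of Ishii--Lions type \cite{IL90}, related to the Brownian couplings of Neel \cite{Neel}. High powers of a quotient of a sub- and a supersolution of the Jacobi equation appear in \cite{EH90}, and a penalized distance between layers is used, in a different way, in \cite{OAI}.

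The third is a removability theorem for stable minimal hypersurfaces in $\R^7$ which accumulate, possibly with infinite area, on a family of parallel hyperplanes (Proposition~\ref{prop:planes}).

We rely on two deep results on minimal hypersurfaces, recalled in Section~\ref{ssec:results}: Wickramasekera's regularity theorem and the stable Bernstein theorem. We do not use the classification of stable solutions of the Bernoulli problem, which fails in $\R^7$.

\section{Proof overview}

Put $m=n-1$. For a unit vector $e$ we define a tilt $F_e$, comparable to the distance from $\nabla u$ to $\{\pm e\}$. The \emph{flatness radius} $r(x)$ is the radius of the largest ball about $x$ in which some $F_e$ is small. In that ball $\Omega$ is a stack of smooth sheets. The goal is to show that $r\equiv\infty$.

\subsection{Bounding the Hessian energy}
Suppose that $r$ is finite, and fix a large scale $\ell$. Testing stability with $F_e$ bounds $\int|D^2u|^2$ in terms of the number of sheets, which is not under control. We test instead with $(F_e-2J)_+$, where $\ell J$ is essentially the distance to the next sheet. Where $r\gg\ell$, the function $J$ is almost a supersolution of the linearized problem (Section~\ref{sec:gap}). Cutting it off where $r\simeq\ell$ costs only $C\ell^{m-2}$ per ball of radius $\ell$, because the gaps in such a ball add up to at most $C\ell$.

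It remains to cut off the test function at a much larger scale. We show in Section~\ref{sec:selection} that, wherever the capacitary potential of $\{r\lesssim\ell\}$ is small, all closely packed sheets share a direction $e$. For this $e$ the test function vanishes there. An averaging argument then gives a center $x$ with $r(x)\le C\ell$ near which the Hessian energy is $O(\ell^{m-2})$.

\subsection{The blow-down}
We rescale by $\ell\to\infty$ around these centers. The area can blow up only along a family $P$ of parallel hyperplanes. Away from $P$ the limit is a smooth stable minimal hypersurface. Weighted versions of the Schoen--Simon--Yau estimates show that its steep part has zero density at points of $P$ (Section~\ref{sec:planes}). By $\eps$-regularity the limit is then a smooth lamination of the whole space. It is flat by the stable Bernstein theorem, and this contradicts $r(x)\le C\ell$.

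\section{The free boundary Allen--Cahn equation: preliminaries}\label{sec:prelim}

\subsection{Notation}
We assume $n\ge3$ and write $m=n-1$. Constants $C$ and $c$ depend only on $n$ unless indicated. Integrals and level sets of functions defined on $\Omega$ are taken within $\Omega$, and $\nabla^eu:=\nabla u-(\partial_eu)e$.

\subsection{The notions of solution}

\begin{defn}
A \emph{global classical solution} is a nonconstant continuous $u:\R^n\to[-1,1]$ such that $\Omega$ is locally the subgraph of a smooth function near each boundary point, $u\in C^\infty(\oO)$, and \eqref{eq:FBAC} holds. The outer normal is $N=u\nabla u$, and $H:=\frac12\partial_N|\nabla u|^2=-\Div_{\partial\Omega}N$ is the mean curvature. The solution is \emph{stable} if
\begin{equation}\label{eq:stab0}
\int_{\partial\Omega}H\xi^2\,d\cH^m\le\int_\Omega|\nabla\xi|^2\,dx
\end{equation}
for all Lipschitz $\xi$ with compact support.
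\end{defn}

Inequality \eqref{eq:stab0} expresses the nonnegativity of the second variation; see \cite{CJK04,CFFS}. Liouville's theorem gives $\partial\Omega\ne\varnothing$. Sections~\ref{sec:prelim}--\ref{sec:selection} and Proposition~\ref{prop:limit} use only $u|_{\oO}$, and remain valid when $\Omega$ is replaced by one of its components.

\begin{lem}\label{lem:modica}
Every global classical solution satisfies $|\nabla u|\le1$. In particular $H\ge0$.
\end{lem}

\begin{proof}
Let $d=\dist(x,\partial\Omega)$ be attained at a point where, say, $u=-1$. Harnack's inequality and Hopf's lemma in $B_d(x)$ give $1+u(x)\le Cd$, so $|\nabla u(x)|\le C$. Hence, for $\delta>0$, the function $f=|\nabla u|^2+\delta u^2-\frac\delta n\sqrt{1+|x|^2}$ attains its maximum on $\oO$. Since $\Delta f\ge\delta(2|\nabla u|^2-1)$, we have $|\nabla u|\le1$ at the maximum point. Thus $f\le1+\delta$, and we let $\delta\downarrow0$.
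\end{proof}

From now on $u$ is a global classical stable solution. Set
\[
Q:=1-|\nabla u|^2,\quad w:=\tfrac12(1+|\nabla u|^2),\quad \nu:=\frac{\nabla u}{w},\quad V:=\frac{|D^2u|^2}{w},
\]
and let $d\mu:=w^2\,dx$ and $\cL\xi:=w^{-2}\Div(w^2\nabla\xi)$. Note that $\frac12\le w\le1$ and $\Delta(w\xi)=w(\cL\xi+V\xi)$. On $\partial\Omega$ we have $\partial_N\nabla u=H\nabla u$ and $\partial_Nw=Hw$. Therefore
\begin{equation}\label{eq:nu}
\cL\nu=-V\nu,\qquad\partial_N\nu=0,\qquad|\nu|\le1,\qquad|\nabla\nu|^2\le CV .
\end{equation}
Testing \eqref{eq:stab0} with $w\xi$ gives
\begin{equation}\label{eq:stab}
\int V\xi^2\,d\mu\le\int|\nabla\xi|^2\,d\mu .
\end{equation}
In particular $\int_{B_R}V\le CR^{m-1}$. For a product $\xi\eta$, \eqref{eq:stab} reads
\begin{equation}\label{eq:stab2}
\int\bigl(V\xi^2\eta^2-\nabla\xi\cdot\nabla(\xi\eta^2)\bigr)\,d\mu\le\int\xi^2|\nabla\eta|^2\,d\mu .
\end{equation}
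The stress tensor $\mathbb T:=wI-\nabla u\otimes\nabla u$ is divergence free, and $\mathbb TN=0$ on $\partial\Omega$. Moreover $0\le\mathbb T\le wI$ and $\operatorname{tr}\mathbb T\ge mw$.

\subsection{Some results}\label{ssec:results}
We start with an inequality of Michael--Simon type \cite{MS73}.

\begin{lem}\label{lem:sobolev}
Let $\phi\ge0$ be Lipschitz with compact support in $\oO$, and let $A=|\{\phi>0\}|$. Then
\[
\int\phi\le C\bigl(A^{1/m}+A^{1/n}\bigr)\int|\nabla\phi| .
\]
\end{lem}

\begin{proof}
Let $\Per$ denote perimeter relative to $\Omega$. By the coarea formula it suffices to prove $|E|\le C\rho_0\Per(E)$ for bounded $E\subset\Omega$, where $\rho_0=C_*(|E|^{1/m}+|E|^{1/n})$. By Besicovitch's theorem, it suffices to find, around each density point of $E$, a ball $B_\rho$ with $\rho\le\rho_0$ and $a(\rho):=|E\cap B_\rho|\le\rho_0\Per(E;B_\rho)$. Suppose that there is none.

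The field $u\nabla u$ has norm and divergence at most one, and equals $N$ on $\partial\Omega$. So the part of the boundary of $E\cap B_\rho$ lying on $\partial\Omega$ has area at most $\Per(E;B_\rho)+a'+a$. The Euclidean isoperimetric inequality gives $ca^{m/n}\le a'+(1+\rho_0^{-1})a$. Hence $a(\rho)\ge c\rho^n$ for $\rho\le c\min\{1,\rho_0\}$. Next, let $\theta(\rho)=\int_{E\cap B_\rho}w$. Integrating $\Div(\mathbb Tx)$ over $E\cap B_\rho$ gives
\begin{equation}\label{eq:monot}
m\theta\le\rho\theta'+\rho\Per(E;B_\rho).
\end{equation}
Thus $e^{2\rho/\rho_0}\rho^{-m}\theta$ is nondecreasing on $(0,\rho_0)$, and $|E|\ge c\min\{\rho_0^m,\rho_0^n\}$. This is false if $C_*$ is large.
\end{proof}

We call a minimal hypersurface $S$, with second fundamental form $A$, \emph{stable} if $\int_S|A|^2\xi^2\le\int_S|\nabla\xi|^2$ for all $\xi\in C^1_c(S)$. The Jacobi operator then has a positive supersolution, so the property passes to the two-sided cover.

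\begin{thm}[\cite{Wic14}]\label{thm:wic}
Let $\bV$ be a stationary integral $7$-varifold in an open subset of $\R^8$. If its regular part is stable and its singular set has zero $\cH^6$-measure, then the singular set is discrete.
\end{thm}

\begin{thm}[\cite{HLW}]\label{thm:bernstein}
A complete, connected, two-sided, stable minimal immersed hypersurface of $\R^7$ is flat.
\end{thm}

For Theorem~\ref{thm:stable} with $n=4,5,6$, the earlier results \cite{CL24,CLMS,Maz24} can be used in place of Theorem~\ref{thm:bernstein}.

\section{The tilt function and the flatness radius}

\subsection{A strict subsolution}
For a small dimensional $\lambda\in(0,\frac1{16}]$ and a unit vector $e$, define
\[
F_e:=w^{-1}\sqrt{|\nabla^eu|^2+\lambda Q^2},\qquad F_0:=|\nu| .
\]
Both take values in $[0,1]$, and $F_e$ is comparable to $\min_\pm|\nabla u\pm e|$.

\begin{lem}\label{lem:tilt}
If $\lambda$ is small, there is $c_0\in(0,1)$ such that $F=F_e$ and $F=F_0$ satisfy, where $F>0$,
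\begin{equation}\label{eq:tilt}
\cL F+VF\ge c_0\frac VF,\qquad\partial_NF=0,\qquad|\nabla F|^2\le CV .
\end{equation}
\end{lem}

\begin{proof}
Put $\Phi=wF$, $p=\nabla u$ and $M=D^2u$. The gradient bound is clear. The boundary condition follows from $\partial_Np=Hp$ and $Q=0$. We must show that $\Phi\Delta\Phi\ge c|M|^2$. For $F_0$ this is the improved Kato inequality for harmonic functions.

For $F_e$, write $\nabla^eu=s\tau$ with $s\ge0$ and $\tau\perp e$ a unit vector. Let $\Pi$ be the projection onto $\{e,\tau\}^\perp$. Since $\nabla Q=-2Mp$ and $\Delta Q=-2|M|^2$,
\begin{align*}
\Phi\Delta\Phi&=|\Pi M|^2+|M\tau|^2+4\lambda|Mp|^2-2\lambda Q|M|^2-\Phi^{-2}|M(s\tau-2\lambda Qp)|^2\\
&=|\Pi M|^2+\lambda|Mv|^2-2\lambda Q|M|^2,\qquad\text{where }v:=\Phi^{-1}(Q\tau+2sp).
\end{align*}
The vector $v$ lies in $\Span\{e,\tau\}$, and
\[
|v|^2=\frac{Q^2+4s^2}{s^2+\lambda Q^2}\ge4+\tfrac34Q^2\ge4Q+\tfrac34 .
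\]
A traceless symmetric $2\times2$ matrix $M_0$ satisfies $|M_0\hat v|^2=\frac12|M_0|^2$ for every unit vector $\hat v$. Since $M$ is traceless, it differs by at most $C|\Pi M|$ from such a matrix acting on $\Span\{e,\tau\}$. So $|M\hat v|^2\ge\frac12|M|^2-C|M||\Pi M|$ for $\hat v=v/|v|$. For small $\lambda$ we obtain
\[
\Phi\Delta\Phi\ge|\Pi M|^2+\tfrac38\lambda|M|^2-C\lambda|M||\Pi M|\ge\tfrac14\lambda|M|^2 .\qedhere
\]
\end{proof}

\begin{prop}[$\eps$-regularity]\label{prop:epsreg}
For $0<\kappa\le c_0/2$ there is $\eps(\kappa)>0$ with the following property. If $F$ is as in Lemma~\ref{lem:tilt}, $R\ge1$, and $|\{F>\kappa/2\}\cap B_{2R}|\le\eps(\kappa)R^m$, then $F\le\kappa$ in $\Omega\cap B_R$.
\end{prop}

\begin{proof}
We iterate as in \cite{Bel25}. For $0<k\le\kappa$, the function $\xi=(F-k)_+$ satisfies $\cL\xi+V\xi\ge c_0V/2$ where it is positive. By \eqref{eq:stab2}, $\int V\xi\eta^2\le C\int\xi^2|\nabla\eta|^2$. Let
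\[
k_i=\kappa(1-2^{-i-1}),\qquad R_i=(1+2^{-i})R,\qquad E_i=\{F>k_i\}\cap B_{R_i}.
\]
Then $\int_{E_{i+1}}|\nabla F|^2\le C_\kappa C^iR^{-2}|E_i|$. Apply Lemma~\ref{lem:sobolev} to $(F-k_{i+1})_+$ times a cutoff between $B_{R_{i+2}}$ and $B_{R_{i+1}}$, and use Cauchy--Schwarz. The numbers $a_i=R^{-m}|E_i|\le1$ satisfy $a_{i+2}\le C_\kappa C^ia_i^{1+1/n}$. Hence $a_i\to0$ if $a_0$ is small.
\end{proof}

The next lemma excludes large regions where $|\nabla u|$ is not close to one. For a related use of the isoperimetric inequality, see \cite{KW}.

\begin{lem}\label{lem:nofat}
For $\delta>0$ and $R\ge1$, we have $|\{Q>\delta\}\cap B_R(x)|\le C_\delta R^{m-1/m}$.
\end{lem}

\begin{proof}
We may take $\delta$ small, and $R$ large depending on $\delta$. Let $\phi$ be a Lipschitz function of $Q$, equal to $1$ for $\delta/2\le Q\le1-\delta$ and to $0$ for $Q\notin[\delta/4,1-\delta/2]$. Testing $\Div(u\nabla u)=|\nabla u|^2$ with $\phi^2\eta^2$ gives $\int\phi^2\eta^2\le C_\delta\int(V\eta^2+|\nabla\eta|^2)$. Thus
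\begin{equation}\label{eq:mid}
|\{\delta/2\le Q\le1-\delta\}\cap B_R(x)|\le C_\delta R^{m-1}.
\end{equation}
Let $f=\min\{1,(2Q/\delta-1)_+\}$, extended by zero to $\R^n$. By \eqref{eq:mid} and Cauchy--Schwarz, $\int_{B_R(x)}|\nabla f|\le C_\delta R^{m-1}$. By the relative isoperimetric inequality, either $\{f=1\}$ or $\{f=0\}$ has measure at most $C_\delta R^{m-1/m}$ in $B_R(x)$. The first alternative is the claim.

In the second, \eqref{eq:mid} and Proposition~\ref{prop:epsreg} give $F_0\le c_0/2$ in $\Omega\cap B_{R/2}(x)$. Since $F_0=1$ on $\partial\Omega$, we get $B_{R/2}(x)\subset\{f=1\}$. Then the second alternative holds for all centers within $R/4$ of $x$, and by repetition for all centers. This contradicts $\partial\Omega\neq\varnothing$.
\end{proof}

\subsection{Sheets}
Fix a small dimensional $\kappa_1\le c_0/2$, as required in the next lemma.

\begin{defn}[Flatness radius]
We let $r(x)=r_u(x)$ be the supremum of all $R\ge0$ such that $F_e\le\kappa_1$ in $\Omega\cap B_R(x)$ for some unit vector $e$.
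\end{defn}

Either $r\equiv\infty$, or $r$ is finite and $1$-Lipschitz on $\R^n$. Suppose that $r(0)>R\ge C$, and use coordinates $(y,z)\in e^\perp\times\R e$. Since $\nabla u$ is close to $\pm e$, the set $\Omega\cap B_{R/4}$ is covered by \emph{sheets}
\[
\{(y,h(y,t)):|y|<R/2,\ |t|<1\},\qquad\text{on which }\pm u=t .
\]
Their closures are disjoint, and $|\nabla_yh|+|h_t-1|\le C\kappa_1$. For related second-order estimates, see \cite{An}.

\begin{lem}\label{lem:sheets}
In this situation the following hold in $\oO\cap B_{R/4}$.
\begin{enumerate}
\item[(a)] $|D^ku|\le C_kR^{1-k}$ for $k\ge1$, and $Q+|\nabla Q|\le CR^{-2}$. On $\partial\Omega$, $|\nabla H|\le CR^{-2}\sqrt H$.
\item[(b)] $H\ge c_1|D^2u|^2$ on $\partial\Omega$, for a dimensional $c_1\in(0,1)$.
\item[(c)] $\min_\pm|\nabla u(x)\pm\nabla u(x')|\le C(1+|x-x'|)/R$ for all $x,x'$.
\end{enumerate}
\end{lem}

\begin{proof}
With $G(p,q)=(1+|p|^2)/q+q$, equation \eqref{eq:FBAC} becomes $\Div DG(\nabla h)=0$, with $G_q(\nabla h)=Q=0$ at $t=\pm1$.

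(a) A derivative $\partial_y^\alpha h$ with $|\alpha|\ge1$ solves the conormal problem for
\[
\Div\bigl(D^2G(\nabla h)\nabla\partial_y^\alpha h+f_\alpha\bigr)=0 .
\]
Here $f_\alpha$ is a sum of products of at least two $y$-derivatives of $\nabla h$, of total order $|\alpha|$, with bounded coefficients. Repeated reflection across $t=\pm1$ turns this into an equation on an $n$-dimensional cylinder of size $R$, with coefficients $C\kappa_1$-close to $2I$. For small $\kappa_1$, interior $W^{1,p}$ estimates hold at scale $R$ for $2\le p\le4n$.

Suppose that the $y$-derivatives of $\nabla h$ of order less than $k$ obey scale-invariant $L^\infty$ bounds. Then those of order $k$ obey such bounds in $L^{4n}$, and those of order $k+1$ in $L^{2n}$. The equation expresses $h_{tt}$ linearly in terms of $\nabla\nabla_yh$. So Morrey's inequality, applied to even periodic extensions, bounds the derivatives of order $k$ in $L^\infty$. By induction and the equation, $|D^kh|\le C_kR^{1-k}$, and the same follows for $u$.

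Since $\partial_y^\alpha Q$ vanishes at $t=\pm1$, we get $|\partial_y^\alpha Q|+|\nabla\partial_y^\alpha Q|\le C_\alpha R^{-2-|\alpha|}$. In particular $H\le CR^{-2}$ and $|\nabla^2H|\le CR^{-4}$. As $H\ge0$, Taylor's formula gives the bound on $\nabla H$.

(b) We have $Q\ge0$ and $-\Delta Q=2|D^2u|^2$. Let $x_0\in\partial\Omega$ lie over $y_0$. The lower bound for the Poisson kernel of a smooth domain gives $H(x_0)\ge c\int(1-t^2)|D^2h|^2$, where the integral is over $\{|y-y_0|<1,\ |t|<1\}$. By the weighted Poincar\'e inequality, this controls the squared $L^2$-oscillation of $\nabla_yh$ there. Schauder estimates for the linear conormal problem then bound $|\nabla\nabla_yh|^2$ at $x_0$, and hence $|D^2u(x_0)|^2$.

(c) By (a), the graphs of the functions $h(\cdot,0)$ have mean curvature $O(R^{-2})$. The difference $d>0$ of two of them solves a linear uniformly elliptic equation, with coefficients smooth at scale $R$ and right-hand side $O(R^{-2})$. Harnack's inequality and the gradient estimate give $|\nabla d|\le C(1+d)/R$. Together with (a), this proves (c).
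\end{proof}

In particular, $r\equiv\infty$ implies $D^2u\equiv0$.

\subsection{Small Hessian energy implies flatness}
Let $e,t$ be orthonormal, $0<\delta<\delta'\le\frac14$, and $R>0$. On $\{|\nabla u-e|<\delta'\}$, the projection onto $e^\perp$ and the function $u$ form local coordinates, with Jacobian in $[\frac34,1]$. A \emph{$t$-curve} is a maximal arc in $\{|\nabla u-e|<\delta',\ |x\cdot t|<R\}$ along which only the coordinate $x\cdot t$ varies. We call it \emph{long} if $x\cdot t$ ranges over all of $(-R,R)$.

If a $t$-curve meets $\{|\nabla u-e|<\delta\}$ and is not long, then $\nabla u$ varies by at least $\delta'-\delta$ along it. So $\int|D^2u|^2\ge c(\delta'-\delta)^2/R$ on the curve. By Fubini's theorem, for $L\ge1$,
\begin{equation}\label{eq:slice}
\bigl|\{x\in B_{LR}:|\nabla u-e|<\delta,\ x\text{ is on a $t$-curve that is not long}\}\bigr|\le\frac{CR^2}{(\delta'-\delta)^2}\int_{B_{(L+3)R}}|D^2u|^2 .
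\end{equation}

\begin{prop}\label{prop:smallhess}
There are dimensional $\eps_1,L_1,R_1>0$ such that, if $R\ge R_1$ and $\int_{B_{L_1R}}|D^2u|^2\le\eps_1R^{m-2}$, then $r(0)\ge R$.
\end{prop}

\begin{proof}
Suppose $r(0)<R$. By Proposition~\ref{prop:epsreg}, $|\{F_e>\kappa_1/2\}\cap B_{2R}|\ge cR^m$ for every $e$. Let $\delta>0$ be small. We use Lemma~\ref{lem:nofat} and the pigeonhole principle, first with an arbitrary $e$ and then with $e=e_1$. This gives unit vectors $e_1,e_2$, whose lines form an angle at least $c$, such that
\[
|\{|\nabla u-e_i|<\delta\}\cap B_{2R}|\ge c_\delta R^m,\qquad i=1,2 .
\]
Let $t_1,\dots,t_{m-1}$ be an orthonormal basis of $\{e_1,e_2\}^\perp$. Fix $i$, complete it by $t_m$ to an orthonormal basis of $e_i^\perp$, and let $K_1$ be large.

Choose a point uniformly at random in the displayed set. For $k=1,\dots,m$ in turn, consider the $t_k$-curve through the current point, with parameters $\delta'=(k+1)\delta$ and $K_1R$. If it is long, move along it to an independent uniform value of $x\cdot t_k$. Otherwise stop. Each step averages the density of the law along curves, so this density stays below $C_\delta R^{-m}$. By \eqref{eq:slice}, the probability of stopping is less than $1/2$ when $L_1$ is large and $\eps_1$ is small, depending on $K_1$ and $\delta$.

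Consider the planes parallel to $\Span\{e_1,e_2\}$ with $|x\cdot t_k|<K_1R$ for $k<m$. More than half of them contain a long $t_m$-curve on which $|\nabla u-e_i|<n\delta$ and $|x\cdot e_i|\le(2+CK_1\delta)R$. So some plane contains such a curve for both values of $i$. If $K_1$ is large and then $\delta$ is small, these two curves cross. At the crossing $\nabla u$ is within $n\delta$ of both $e_1$ and $e_2$, which is impossible.
\end{proof}

\section{The gap function}\label{sec:gap}

In this section and the next, $r$ is assumed finite.

\begin{prop}\label{prop:gap}
There are dimensional $K_0,c_2>0$ such that, for every $\ell\ge1$, there is a locally Lipschitz function $J$ on $\oO\cap\{r>K_0\ell\}$ with the following properties.
\begin{enumerate}
\item[(a)] $c_2/\ell\le J\le1$ and $|\nabla J|\le CJ/\ell$.
\item[(b)] Near each point of $\{J<1\}$, $J$ is the minimum of finitely many smooth functions, each satisfying
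\[
\cL J+(1-c_0/2)VJ\le0,\qquad\partial_NJ\ge0 .
\]
\item[(c)] $\int_{B_\ell(x)\cap\{r>K_0\ell\}}J\le C\ell^m$ for every $x$.
\end{enumerate}
\end{prop}

\begin{proof}
We choose a small $\eps$, then a large $B$, then $K_0$. The symbol $o(1)$ refers to $K_0\to\infty$. Constants in $O(\cdot)$ may depend on $\eps$ and $B$, but $C$ does not.

\smallskip\noindent\emph{Step 1: The distance to another sheet.}
Work near a point of a sheet $\Omega_1$ where $r>K_0\ell$. Let $\Omega_2$ be another sheet within distance $10\ell$. Then $\rho=\dist(\cdot,\Omega_2)$ is smooth near this point. Change the sign of $u$ on $\Omega_1$, if needed, so that $\nabla u\cdot\nabla\rho>0$. Set
\[
j:=\rho-1-u+c_1,\qquad v:=\nabla j,\qquad M':=D^2\rho,\qquad D:=-\Delta j=-\Delta\rho .
\]
The shortest segment to $\Omega_2$ crosses $\{u=-1\}$, so $\rho\ge1+u$. Hence $c_1\le j\le\rho+c_1\le Cj$. Lemma~\ref{lem:sheets} gives $|v|\le Cj/r$ and $|\nabla^kM'|\le C_kr^{-1-k}$. Also $\nabla v=M'-D^2u$.

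Let $\lambda_i$ be the principal curvatures of $\partial\Omega_2$ at the nearest point, with sum $H'\ge0$. Then
\[
D=\sum_i\frac{\lambda_i}{1-\rho\lambda_i}=H'+\rho\sum_i\frac{\lambda_i^2}{1-\rho\lambda_i}.
\]
By Lemma~\ref{lem:sheets}(a),(b), this implies
\begin{equation}\label{eq:D}
D\ge(1-o(1))\,j|M'|^2,\qquad|\Delta v|=|\nabla D|\le C\bigl(r^{-2}\sqrt{H'}+r^{-1}|M'|\bigr)\le Cr^{-1}\sqrt{D/j}.
\end{equation}
Write $\partial_u=\nabla u\cdot\nabla$, so that $\partial_N=u\,\partial_u$. From $|\nabla\rho|=1$ we get
\begin{equation}\label{eq:du}
\partial_uj=\tfrac12(Q-|v|^2),\qquad M'\nabla u=-M'v,\qquad\partial_uv=-M'v+\tfrac12\nabla Q .
\end{equation}
Define
\begin{gather*}
J_0:=j-\frac{\eps j^2}\ell-Bj|v|^2,\qquad \mathsf B:=\frac12\Bigl(1-\frac{2\eps j}\ell-B|v|^2\Bigr)I-2BjM',\qquad E:=\mathsf B(v,v),\\
\hat J:=J_0+uE+\frac\eps{3\ell}u^2|v|^2-B\ell Q^2 .
\end{gather*}
Then $\|\mathsf B\|\le1$, $\nabla\mathsf B=O(1/r)$ and $\nabla^2\mathsf B=O(1/(r\ell))$. Moreover
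\begin{equation}\label{eq:Jsize}
|\hat J-j|\le C\eps j,\qquad|\nabla\hat J|\le2|v|+2B\ell Q|\nabla Q|\le Cj/r .
\end{equation}

\smallskip\noindent\emph{Step 2: The boundary inequality.}
On $\partial\Omega_1$ we have $Q=0$ and $\nabla Q=-2Hu\nabla u$. By \eqref{eq:du}, $v\cdot\nabla Q$ and $\mathsf B(v,\nabla Q)$ are $O(|v|^2/r^2)$. Hence
\[
\partial_uJ_0=-E+O(|v|^2/r),\qquad\partial_uE=O(|v|^2/r),\qquad\partial_u|v|^2=O(|v|^2/r).
\]
The terms $\pm E$ cancel, and $\partial_N\hat J=\frac{2\eps}{3\ell}|v|^2+O(|v|^2/r)\ge0$.

\smallskip\noindent\emph{Step 3: The interior inequality.}
Let $\mathcal G:=D+j|\nabla v|^2+|v|^2/\ell+\ell|\nabla Q|^2$. By \eqref{eq:D} and the preceding bounds, each of
\[
j|v||\Delta v|,\qquad|v|^2/r,\qquad|v||\nabla v|/r,\qquad D|v|^2,\qquad\ell Q|D^2u|^2
\]
is $o(1)\mathcal G$. Up to errors $o(1)\mathcal G$ we therefore have
\begin{align*}
\Delta J_0&\le-(1-C\eps)D-2\eps|v|^2/\ell-2Bj|\nabla v|^2,\\
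\Delta(uE)=2\partial_uE+u\Delta E&\le C|v||\nabla Q|+C|\nabla v|^2,\\
\Delta\bigl(\tfrac\eps{3\ell}u^2|v|^2\bigr)&\le\eps|v|^2/\ell+C|\nabla v|^2,\\
\Delta(-B\ell Q^2)&\le-2B\ell|\nabla Q|^2,\\
(\cL-\Delta)\hat J&\le C|v||\nabla Q| .
\end{align*}
Take $B=C'/\eps$ with $C'$ large, and then $K_0$ large. Since $j\ge c_1$, the sum gives
\[
\cL\hat J\le-(1-C\eps)j|M'|^2-Bj|\nabla v|^2\le-(1-C\eps)j|D^2u|^2 .
\]
In the last step we used $|D^2u|^2\le(1+\eps)|M'|^2+(1+\eps^{-1})|\nabla v|^2$. For small $\eps$, the function $\hat J$ thus satisfies both inequalities in (b).

\smallskip\noindent\emph{Step 4: Conclusion.}
Let $J$ be the minimum of $1$ and of the functions $\hat J/\ell$ associated with the other sheets within distance $10\ell$. Sheets at distance at least $5\ell$ give values larger than $1$. So $J$ is locally Lipschitz, (b) holds, and (a) follows from \eqref{eq:Jsize}.

For (c), consider a segment of length $2\ell$ in the direction $e$ of the sheets. Each sheet meets it in length at most $3$. On each sheet but the last, $J\le Cd/\ell$, where $d\ge1$ is the distance along the line between the zero of $u$ on that sheet and on the next one. These distances add up to at most $C\ell$. So $\int J\le C$ on the segment.
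\end{proof}

\section{Selection of direction and center}\label{sec:selection}

Fix $\ell\ge1$. Let $K>K_0$ be a large dimensional constant, determined in Lemma~\ref{lem:cross}, and set
\[
\cK:=\{x\in\R^n:r(x)\le2K\ell\}.
\]
Where $J<1$ and $F_e>0$, put $X=\nabla\log F_e$ and $Y=-\nabla\log J$. By \eqref{eq:tilt} and Proposition~\ref{prop:gap}(b), each smooth branch of $J$ satisfies
\[
\cL\log\frac{F_e}J\ge\frac{c_0V}{2F_e^2}-|X|^2+|Y|^2\ge\frac{c_0}4V-(1-c)|X|^2+|Y|^2 .
\]
Fix a dimensional $q\ge\max\{2,1/c\}$. Then $(1-c)|X|^2\le|Y|^2+q|X+Y|^2$. Hence the branches of $\Xi_e:=(F_e/J)^q$ satisfy
\begin{equation}\label{eq:Xi}
\cL\Xi_e\ge\tfrac{c_0}4V,\qquad\partial_N\Xi_e\le0\qquad\text{in }\{\Xi_e>1\}.
\end{equation}
By \eqref{eq:nu}, we can fix $c_3>0$ so that $c_3\bigl(V+\cL|\nu-b|^2\bigr)\le\frac{c_0}4V$ for all vectors $|b|\le1$.

\subsection{A two-point maximum principle}

\begin{defn}
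A point $y\in\oO\cap B_\rho$ is \emph{$\delta$-steady in $B_\rho$} if there is a continuous function $v$ on $\oO\cap\overline B_\rho$ such that:
\begin{itemize}
\item $v(y)\le\delta$, $v\ge c_3|\nu-\nu(y)|^2$, and $\{v<1\}$ does not meet $\cK$;
\item near each point of $\{v<1\}$, $v$ is the minimum of finitely many smooth functions satisfying $\cL v\le-c_3V+\delta\rho^{-2}$ and $\partial_Nv\ge0$.
\end{itemize}
\end{defn}

\begin{lem}\label{lem:cross}
If $K$ is large, there are $L\ge2$ and $\delta>0$, depending on $n$ and $\ell$, with the following property. Let $T\ge1$, and let $y_1,y_2\in\overline B_T$ be $\delta$-steady in $B_{LT}$. Put $e_i=\nabla u(y_i)/|\nabla u(y_i)|$. Then $F_{e_1}(y_2)<c_2/\ell$.
\end{lem}

\begin{proof}
\emph{Step 1: A barrier.}
For $s\in\R^n$ let $g^i_\gamma(s)=(s_i^2+\gamma^2|s|^2)^{1/4}$. For small $\gamma$, on the unit sphere,
\[
\partial_{kk}g^i_\gamma\le\gamma^{1/2}\ \ (k\ne i),\qquad\partial_{ii}g^i_\gamma\le\gamma^{-3/2},\qquad\partial_{ii}g^i_\gamma\le-\tfrac15\ \text{ if }|s_i|\ge n^{-1/2}.
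\]
Fix a small dimensional $\gamma$ and set $\omega=g^1_\gamma+g^2_\gamma+\gamma^{-2}\sum_{k\ge3}g^k_{\gamma^5}$. This function is homogeneous of degree $1/2$. Considering the largest coordinate of $s\ne0$, we see that one of
\begin{equation}\label{eq:three}
\partial_{11}\omega,\qquad\partial_{22}\omega,\qquad\partial_{11}\omega+\partial_{kk}\omega\quad(k\ge3)
\end{equation}
is at most $-c|s|^{-3/2}$.

\smallskip\noindent\emph{Step 2: The minimum.}
Suppose that the conclusion fails. Since $Q(y_2)\le C(K\ell)^{-2}$, the lines of $e_1$ and $e_2$ form an angle at least $c/\ell$. Let $t_3,\dots,t_n$ be an orthonormal basis of $\{e_1,e_2\}^\perp$, and complete it by $\tau_i$ to an orthonormal basis of $e_i^\perp$. The vectors
\[
\tau_1-\tau_2,\quad\tau_1+\tau_2,\quad2t_3,\ \dots,\ 2t_n
\]
are orthogonal. Let $\mathsf A$ be the linear map sending them to the standard basis. Then $\|\mathsf A\|\le C\ell$ and $\|\mathsf A^{-1}\|\le2$.

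Put $\pi(x)=x-u\nu$. By \eqref{eq:nu}, $\partial_N\pi=0$, and $|\cL\pi|\le C\sqrt V$ outside $\cK$. Let $v_i$ be the functions in the definition of steadiness. With $s=\mathsf A(\pi(x_1)-\pi(x_2))$, minimize
\[
\Theta(x_1,x_2)=\frac{\delta}{\sqrt T}\,\omega(s)+\sum_{i=1}^2\Bigl(v_i(x_i)+\delta'\frac{|\pi(x_i)|^2}{(LT)^2}+\eps'u(x_i)^2\Bigr)
\]
over $(\oO\cap\overline B_{LT})^2$. Here $\delta'=C'\delta\sqrt\ell$ with $C'$ large, and $\eps'>0$ is arbitrarily small. For large $L$ we have $\Theta(y_1,y_2)\le\delta'/4$. So a minimum point $(x_1,x_2)$ lies in $B_{LT}\times B_{LT}$ and has $v_i(x_i)\le\delta'$. For small $\delta$ it follows that $x_i\notin\cK$ and $|\nabla u(x_i)-e_i|\le C/(K\ell)$. If $K$ is large, Lemma~\ref{lem:sheets}(c) then forces $|x_1-x_2|\ge3$. Thus $0<|s|\le C\ell LT$.

Replace each $v_i$ by a smooth branch active at $x_i$. The outer normal derivative of $\Theta$ in either variable is at least $2\eps'$. So both points lie in $\Omega$, and $\nabla\Theta=0$ and $D^2\Theta\ge0$ there.

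\smallskip\noindent\emph{Step 3: The contradiction.}
We sum $D^2\Theta$ over the $n$ directions
\[
(e_1,e_2),\qquad(\tau_1,\pm\tau_2),\qquad(t_k,\pm t_k)\quad(k\ge3).
\]
In each variable these form an orthonormal basis. The matrix $D\pi(x_i)$ is within $C/(K\ell)$ of the projection onto $e_i^\perp$. Hence, up to errors $C/K$, the derivatives of $s$ in these directions are respectively: zero; the first or the second basis vector; zero or the $k$-th basis vector. We choose the signs that produce the negative quantity in \eqref{eq:three}, and fix $K$ so large that the errors are absorbed.

Since $\nabla\Theta=0$, we may add the first-order part of $\cL$ in each variable. With $\bar V=V(x_1)+V(x_2)$ we get
\[
0\le-c_3\bar V-\frac{c\,\delta}{\sqrt T\,|s|^{3/2}}+C\Bigl(\frac{\delta\ell}{\sqrt{T|s|}}+\frac{\delta'}{LT}\Bigr)\sqrt{\bar V}+\frac{C\delta'}{(LT)^2}+C\eps' .
\]
We apply Young's inequality to the third term. If $\delta\ell^2\sqrt{\ell L}$ is small, then, using $|s|\le C\ell LT$ and letting $\eps'\downarrow0$, we obtain $c(\ell L)^{-3/2}\le C\ell^{1/2}L^{-2}$. This is false when $L$ is a large multiple of $\ell^4$.
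\end{proof}

\begin{prop}[Choice of direction]\label{prop:direction}
There are $\Lambda\ge1$ and $\eps_\ell\in(0,\frac12)$, depending on $n$ and $\ell$, such that the following holds. Let $R\ge1$, and let $\varphi\ge0$ be smooth on $\oO$, with
\[
\cL\varphi\le(\Lambda R)^{-2},\qquad\partial_N\varphi=0,\qquad\varphi\ge\tfrac12\ \text{ on }\cK\cap\oO\cap B_{\Lambda R}.
\]
Then there is a unit vector $e$ such that $F_e\le2J$ in $B_R\cap\{\varphi\le\eps_\ell\}$.
\end{prop}

\begin{proof}
Let $M=2+(\ell/c_2)^q$, so that $\Xi_e\le M$, and let $\eps_\ell=1/(2M)$. In $\oO\cap B_{\Lambda R}$ define $G_e=\max\{1,\Xi_e-2M\varphi\}$ outside $\cK$, and $G_e=1$ on $\cK$. This function is continuous. Let $L,\delta$ be given by Lemma~\ref{lem:cross}, and set $I=\lceil M/\delta\rceil$ and $L'=L^{I+1}$.

Suppose that the conclusion fails for a vector $e$. Then the nondecreasing function $\mathsf m(T)=\max_{\overline B_T}G_e$ takes values in $[3,M]$ for $R\le T<\Lambda R$. Given $T_0\ge R$ and $L_0\ge2$ with $L_0^{I+1}T_0<\Lambda R$, there is therefore $T=L_0^iT_0$, with $0\le i\le I$, such that $\mathsf m(L_0T)-\mathsf m(T)\le\delta$. Let $y$ be a maximum point of $G_e$ in $\overline B_T$, and put
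\[
v=\mathsf m(L_0T)-G_e+c_3|\nu-\nu(y)|^2 .
\]
Where $v<1$ we have $G_e>1$. So \eqref{eq:Xi} shows that $y$ is $\delta$-steady in $B_{L_0T}$, provided that $2M(\Lambda R)^{-2}\le\delta(L_0T)^{-2}$. Moreover $F_e(y)>J(y)\ge c_2/\ell$.

Take $\Lambda=2\sqrt{M/\delta}\,(L')^{I+1}$, and suppose that every $e$ fails. The construction with any $e$ and $(T_0,L_0)=(R,L')$ gives $y_1\in\overline B_{T_1}$, steady in $B_{L'T_1}$. Let $e_1$ be the direction of $\nabla u(y_1)$. The construction with $e_1$ and $(T_0,L_0)=(T_1,L)$ gives $y_2\in\overline B_{T_2}$, steady in $B_{LT_2}\subset B_{L'T_1}$, with $F_{e_1}(y_2)>c_2/\ell$. The point $y_1$ is also steady in $B_{LT_2}$. This contradicts Lemma~\ref{lem:cross}.
\end{proof}

\subsection{A center with bounded Hessian energy}

\begin{prop}\label{prop:selection}
For every $\ell\ge1$ there is $R_\ell$, depending only on $n$ and $\ell$, with the following property. If $r(0)\le\ell$, then there is $x\in B_{R_\ell}$ such that
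\[
r(x)\le C\ell\qquad\text{and}\qquad\int_{B_{t\ell}(x)}|D^2u|^2\le Ct^{n+1}\ell^{m-2}\quad\text{for }1\le t\le\ell .
\]
The constant $C$ depends only on $n$.
\end{prop}

\begin{proof}
Tile $\R^n$ by cubes $\mathsf q$ of side $\ell$, and set $\mathsf k(\mathsf q)=\ell^{2-m}\int_{\mathsf q}V$. For $E\subset\R^n$, let $\cN(E)$ be the number of cubes meeting $\cK\cap E$.

\smallskip\noindent\emph{Step 1: Testing stability.}
Let $\chi=\min\{1,(r/(K\ell)-1)_+\}$, so that $\chi=1$ outside $\cK$. On $\{\chi>0\}$ we have $V+|\nabla F_e|^2\le C\ell^{-2}$. Fix $e$, and write $F=F_e$ and
\[
\xi=(F-2\chi J)_+ .
\]
Let $R\ge10n\ell$, and let $\eta$ be a cutoff between $B_{R/2}(y)$ and $B_R(y)$. By Proposition~\ref{prop:gap}(b), the inequality $\cL J\le-(1-c_0/2)VJ\mathbf 1_{\{J<1\}}$ holds weakly, for nonnegative test functions which need not vanish on $\partial\Omega$. Test it with $2\chi\xi\eta^2$, test \eqref{eq:tilt} with $\xi\eta^2$, and subtract. The terms containing $\nabla\chi$ are supported in $\cK\cap\{\chi>0\}$. So is the term coming from $\{J=1\}$, since $\xi=0$ on $\{J=1\}\setminus\cK$. All these terms are bounded by $C\ell^{-2}J$. Hence, by Proposition~\ref{prop:gap}(c),
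\[
\int\bigl(V\xi^2\eta^2-\nabla\xi\cdot\nabla(\xi\eta^2)\bigr)d\mu\ge c_0\int\Bigl(\frac1F-\chi J\Bigr)V\xi\eta^2\,d\mu-C\ell^{m-2}\cN(B_R(y)).
\]
Since $\chi J\le1/2$ where $\xi>0$, \eqref{eq:stab2} gives
\[
\int_{B_{R/2}(y)}\frac{V\xi}F\le CR^{-2}\int_{B_R(y)}\xi^2+C\ell^{m-2}\cN(B_R(y)).
\]
Next, test \eqref{eq:tilt} with $\chi J\min\{1,F/\gamma\}$ times a cutoff at scale $\ell$. The derivative of the last factor gives a term with the favorable sign. Letting $\gamma\downarrow0$ and using Proposition~\ref{prop:gap}(a),(c), we find $\int_{\mathsf q}V\chi J/F\le C\ell^{m-2}$ for every cube. Now $F\le\xi+2\chi J$, and $V=0$ almost everywhere on $\{F=0\}$. Therefore
\begin{equation}\label{eq:local}
\sum_{\mathsf q\subset B_{R/2}(y)}(\mathsf k(\mathsf q)-C)_+\le C\ell^{2-m}R^{-2}\bigl|\{\xi>0\}\cap B_R(y)\bigr|+C\cN(B_R(y)).
\end{equation}

\smallskip\noindent\emph{Step 2: A capacitary potential.}
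Let $T_0=10n\ell\Lambda$, let $I$ be a large integer depending on $n$ and $\ell$, and put $\sigma=2^IT_0+10n\ell^2$. Since $1\le\cN(B_\rho)\le C(1+\rho)^n$, there is $\rho$, bounded in terms of $n$ and $\sigma$, such that
\[
\cN(B_{\rho+4\sigma})\le2\cN_0,\qquad\cN_0:=\cN(B_\rho).
\]
Let $\psi\ge0$ be smooth, positive on $\cK\cap\overline B_{\rho+3\sigma}$, and supported in the $\ell$-neighborhood of this set. For $T=2^iT_0$ with $0\le i\le I$, let $\varphi_T$ minimize
\[
\int\bigl(|\nabla\varphi|^2+T^{-2}\varphi^2+\beta\psi(1-\varphi)^2\bigr)\,d\mu
\]
in $H^1(\Omega)$, and let $\mathsf c(T)$ be the minimum. Then $\varphi_T$ is smooth on $\oO$, $0\le\varphi_T\le1$, $\partial_N\varphi_T=0$ and $\cL\varphi_T\le T^{-2}$. A competitor equal to $1$ on $\spt\psi$ shows that $\mathsf c(T)\le C\ell^n\cN_0$, for every $\beta$. So $1-\varphi_T\to0$ in $L^2_{\rm loc}(\oO\cap\{\psi>0\})$ as $\beta\to\infty$. By the local maximum principle the convergence is locally uniform. We fix $\beta$ so that all the $\varphi_T$ are at least $1/2$ on $\cK\cap\oO\cap B_{\rho+3\sigma}$.

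Using $\varphi_T$ as a competitor for $2T$ gives $\mathsf c(T)-\mathsf c(2T)\ge\frac34T^{-2}\int\varphi_T^2\,d\mu$. Hence for one of these values of $T$,
\begin{equation}\label{eq:cap}
T^{-2}\int\varphi_T^2\le C\ell^n\cN_0/I .
\end{equation}

\smallskip\noindent\emph{Step 3: Averaging.}
Put $R=T/\Lambda$. Cover $B_{\rho+\sigma}$ by balls $B_{R/4}(y)$ centered in it, such that the balls $B_R(y)$ have bounded overlap. For each $y$, use \eqref{eq:local} with the direction given by Proposition~\ref{prop:direction}. Then $\{\xi>0\}\cap B_R(y)\subset\{\varphi_T>\eps_\ell\}$. By \eqref{eq:cap}, with $I\ge\Lambda^2\eps_\ell^{-2}\ell^n$, we obtain
\[
\sum_{\mathsf q\cap B_{\rho+\sigma}\ne\varnothing}(\mathsf k(\mathsf q)-C)_+\le C\cN_0 .
\]
Choose a point of $\cK\cap B_\rho$ in each of the $\cN_0$ cubes that meet this set. Averaging over these points, we find one of them, $x$, with
\[
\sum_{\mathsf q\cap B_{\rho+\sigma}\ne\varnothing}\Bigl(1+\frac{\dist(x,\mathsf q)}\ell\Bigr)^{-n-1}\mathsf k(\mathsf q)\le C .
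\]
This point has the required properties.
\end{proof}

\section{Stable minimal hypersurfaces between hyperplanes}\label{sec:planes}

Let $P\subset\R^7$ be a nonempty closed union of hyperplanes $\{x_7=\text{const}\}$. Let $S$ be a smooth, stable, properly embedded minimal hypersurface of $\R^7\setminus P$, with local unit normal $\bn$. Integrals in this section are taken with respect to $\sigma=\theta\,\cH^6|_S$, where $\theta>0$ is locally constant. Write
\[
a=|A|,\qquad F=|\nabla_Sx_7|,\qquad\zeta=\dist(\cdot,P),\qquad g=F/\zeta .
\]

\begin{prop}\label{prop:planes}
Assume that $\int_{B_R}a^2<\infty$ for all $R$. Assume also that there is a closed set $Z$, with $\cH^5(Z)=0$, such that $g$ is bounded near each point of $P\setminus Z$. Then, for all $x\in P$ and $\kappa>0$,
\[
\sigma\bigl(\{F\ge\kappa\}\cap B_\rho(x)\bigr)=o(\rho^6)\qquad\text{as }\rho\downarrow0 .
\]
\end{prop}

\begin{proof}
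Below, ``integrable'' means integrable over $S\cap B_R$ for every $R$.

\smallskip\noindent\emph{Step 1: A Hardy inequality.}
We claim that, for $p\ge2$, $b\ge0$ and $R\ge5$,
\begin{equation}\label{eq:hardy}
\int_{B_R\cap\{g\ge1\}}(Fg)^p\zeta^{-b}\le C_{p}\int_{B_{2R}}a^p\zeta^{-b}.
\end{equation}
Work in one component of $\R^7\setminus P$, and let $z\ge\zeta$ be the distance to one of its boundary hyperplanes. For $i\le6$ set $k=(2R-|x|)^{-1}$ and $\psi=(|\bn_i|-kz)_+$ in $B_{2R}$. Almost every $2$-plane parallel to the $x_i$ and $x_7$ axes misses $Z$. In such a plane, $S\cap\{\psi>0\}$ is a union of arcs along which $|dz/ds|\ge|\bn_i|>kz$, where $s$ is arclength. We parametrize them by $z$.

No arc reaches $z=0$. Indeed, near $z=0$ we have $F\le C'z$ in this plane, so the arc would be a graph over a bounded $x_i$-interval with $|dz/dx_i|\le2C'z$. Hence each arc starts at a point where $z>0$ and $\psi=0$. Since $|\nabla k|\le k^2$,
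\[
\frac{d\psi}{dz}\le\frac a{|\bn_i|}-k+\frac{k^2z}{|\bn_i|}\le\frac a{|\bn_i|}.
\]
Integrating the derivative of $\psi^{2p-1}z^{1-p-b}$ over an initial part of the arc, and using $\psi\le|\bn_i|$, we get
\[
\int\Bigl(\frac{\psi^2}z\Bigr)^pz^{-b}\frac{dz}{|\bn_i|}\le C_p\int a\Bigl(\frac{\psi^2}z\Bigr)^{p-1}z^{-b}\frac{dz}{|\bn_i|}.
\]
The area element is $dz/|\bn_i|$ times Lebesgue measure on the family of planes. H\"older's inequality on each arc therefore gives $\int(\psi^2/z)^pz^{-b}\le C_p\int_{B_{2R}}a^pz^{-b}$. At each point of $B_R\cap\{g\ge1\}$, some choice of $z$ and $i$ has $z=\zeta$ and $\psi\ge F/5$. This proves \eqref{eq:hardy}. In particular,
\begin{equation}\label{eq:Fg}
F^2g^2\mathbf 1_{\{g\ge1\}}\ \text{ is integrable.}
\end{equation}

\smallskip\noindent\emph{Step 2: A weighted form of the argument of \cite{SSY75}.}
Where $F>0$, let $a_1=|A\nabla x_7|/F$. Then $a_1^2\le\frac56a^2$, $|\nabla F|^2=(1-F^2)a_1^2$, and $F\Delta F=(1-F^2)a^2-a_1^2$. Together with Simons' inequality, this gives
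\begin{equation}\label{eq:logs}
\Delta\log F\ge-\tfrac45|\nabla\log F|^2-\tfrac56a^2,\qquad\Delta\log a\ge-\tfrac23|\nabla\log a|^2-a^2 .
\end{equation}
For small $\eps>0$ it also gives
\begin{equation}\label{eq:logsmall}
\Delta\log F\ge-(\tfrac45+\eps)|\nabla\log F|^2+\frac{\eps a^2}{2F^2}\qquad\text{where }F^2\le\eps/3 .
\end{equation}
Let $f$ be $F$ or $a$, let $X=\nabla\log f$, and write these inequalities as $\Div X\ge-\delta|X|^2-\vartheta a^2$. The function $\zeta$ is superharmonic on $S$. So, for $t>0$, the field $Y=-\nabla\log(\zeta+t)$ satisfies $\Div Y\ge|Y|^2$.

Consider $\phi=\Psi(f)(\zeta+t)^{-q}$, where $\Psi$ is piecewise a power, with exponent $s$. Then $W:=\nabla\log\phi=sX+qY$. Test the inequalities for $\Div X$ and $\Div Y$ with $\alpha\phi^2\eta^2$ and $\beta\phi^2\eta^2$, test stability with $\tau\phi\eta$, and add. Here $0\le\tau\le1$, and $\eta$ has compact support in $S$. Apart from terms containing $\nabla\eta$ or $\nabla\tau$, the result is
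\[
\int\phi^2\eta^2\bigl(\mathfrak q+(\tau^2-\alpha\vartheta)a^2\bigr)\le0,\qquad\mathfrak q:=\alpha(2W\cdot X-\delta|X|^2)+\beta(2W\cdot Y+|Y|^2)-\tau^2|W|^2 .
\]
We use the following parameters. The last three columns are the coefficients of $\mathfrak q$.
\[
\begin{array}{c|cccc|cc|ccc}
f&\delta&q&\alpha&\beta&s&\tau&|X|^2&X\cdot Y&|Y|^2\\ \hline
F&4/5&1&6/5&2/5&7/4&1&71/400&3/10&1/5\\
F&4/5&1&6/5&2/5&2&0&96/25&4&6/5\\
a&2/3&0&1&0&1&1&1/3&-&-\\
a&2/3&1/2&1&1/5&1&1&1/3&2/5&3/20\\
a&2/3&1/2&1&1/5&3/2&1&1/12&1/10&3/20
\end{array}
\]
Each form is positive definite; in the third row $Y$ does not occur. This persists under small changes of the parameters, and when $\tau$ decreases. We lower $\alpha$ slightly, so that $1-\alpha\vartheta>0$ in \eqref{eq:logs}. By Young's inequality, the terms containing $\nabla\eta$ then cost at most $C\int\phi^2|\nabla\eta|^2$.

In each application, $\eta$ contains a fixed cutoff in $\R^7$ and a factor $\eta_\gamma(\zeta)$ rising from $0$ to $1$ on $[\gamma,2\gamma]$. Note that $|\nabla\eta_\gamma|\le Cg\mathbf 1_{\{\zeta\le2\gamma\}}$. We let first $\gamma\downarrow0$ and then $t\downarrow0$.

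\smallskip\noindent\emph{Step 3: $a^2g^2$ is integrable.}
Fix a small $\eps$ and let $\tau=\min\{1,3F^2/\eps\}^\eps$, so that $|\nabla\log\tau|\le2\eps|X|$. Choose $\kappa'>0$ so small that $\tau\le\eps$ for $F\le\kappa'$, and let
\[
\Psi(F)=\min\{F^2,(\kappa')^{1/4}F^{7/4}\}\simeq F^2 .
\]
The first row applies where $F>\kappa'$ and the second where $F<\kappa'$. Where $\tau<1$ we use \eqref{eq:logsmall} in place of \eqref{eq:logs}. We obtain
\[
\int a^2F^2(\zeta+t)^{-2}\eta^2\le C\int F^4(\zeta+t)^{-2}|\nabla\eta|^2 .
\]
Include in $\eta$ a third factor, rising from $0$ to $1$ as $g$ goes from $1$ to $2$. On $\{1\le g\le2\}$ we have $|\nabla g|\le C(a+F)/\zeta$. So this factor contributes at most $C(a^2+F^2)\mathbf 1_{\{g\ge1\}}$ to the right-hand integrand, which is integrable by \eqref{eq:Fg}. By \eqref{eq:Fg} again, the fixed cutoff contributes a bounded amount, and the contribution of $\eta_\gamma$ tends to zero for fixed $t$. So $a^2g^2$ is integrable on $\{g\ge2\}$, and hence everywhere.

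\smallskip\noindent\emph{Step 4: $a^3/\zeta$ is integrable.}
By Step~3, $\int a^2|\nabla\eta_\gamma|^2\to0$ locally. So the third row, with $\phi=a$, shows that $a^4+|\nabla a|^2$ is integrable. Test the inequality $\frac12\Delta F^2\ge(1-2F^2)a^2$ with $a\eta^2/\zeta$. Since $|\nabla F|\le a$ and $|\nabla\eta|\le C(1+g)$,
\[
\int\frac{a^3}\zeta\eta^2\le C\int_{\spt\eta}\bigl(ga^3+ga|\nabla a|+g^2a^2+ga^2\bigr).
\]
The right-hand side is bounded, by Cauchy--Schwarz.

\smallskip\noindent\emph{Step 5: Conclusion.}
Use the last two rows with $\Psi(a)=a\min\{a,M\}^{1/2}$. The contribution of $\eta_\gamma$ tends to zero by Step~3. That of the fixed cutoff is bounded, uniformly in $t$ and $M$, by Step~4. Letting $M\to\infty$, we find that $a^5/\zeta$ is integrable. By \eqref{eq:hardy} with $p=5$ and $b=1$, so is $F^{10}\zeta^{-6}\mathbf 1_{\{g\ge1\}}$. For $x\in P$ and $\rho\le\kappa$ we have $\zeta\le\rho$ in $B_\rho(x)$, and hence
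\[
\rho^{-6}\sigma\bigl(\{F\ge\kappa\}\cap B_\rho(x)\bigr)\le\kappa^{-10}\int_{B_\rho(x)\cap\{g\ge1\}}F^{10}\zeta^{-6}\longrightarrow0 .\qedhere
\]
\end{proof}

\section{Final contradiction argument}

From now on $n=8$ and $m=7$.

\subsection{Blow-down with bounded Hessian energy}
Let $u_k$ be global classical stable solutions, with layers $\Omega_k$, and let $\ell_k\to\infty$. Assume that
\begin{equation}\label{eq:hyp}
\sup_k\frac{r_{u_k}(0)}{\ell_k}<\infty,\qquad\limsup_{k\to\infty}\ell_k^{-5}\int_{B_{t\ell_k}}|D^2u_k|^2<\infty\quad\text{for all }t>0 .
\end{equation}
Let $\sigma_k$ be the image of $\frac12\ell_k^{-7}\,dx|_{\Omega_k}$ under $x\mapsto(x/\ell_k,\nabla u_k(x))$. We pass to a subsequence along which $r_{u_k}(\ell_k\,\cdot)/\ell_k$ converges locally uniformly to a finite function $r_\infty$, and $\sigma_k(U)$ converges in $[0,\infty]$ for all $U$ in a countable basis of open sets.

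Let $\widehat P$ be the closed set of points all of whose neighborhoods have mass tending to infinity. Its projection $P\subset\R^8$ is the area blow-up set, as in \cite{Whi16}. Put $Z=\{r_\infty=0\}$.

\begin{prop}\label{prop:limit}
Along a further subsequence, the following hold.
\begin{enumerate}
\item[(a)] $Z$ has locally finite $\cH^5$-measure. Outside $Z$, the sheets of $\ell_k^{-1}\Omega_k$ converge smoothly to a minimal lamination whose tangent planes are locally Lipschitz.
\item[(b)] $P$ is a union, possibly empty, of parallel hyperplanes. They are tangent to the lamination outside $Z$.
\item[(c)] In $\R^8\setminus P$, the $\sigma_k$ converge to a stationary integral varifold $\bV$. Its support $S$ has a discrete singular set and a stable regular part, and $\int_{B_t}|A|^2\,d\|\bV\|<\infty$ for all $t$.
\item[(d)] There is a dimensional $\eps_2>0$ with the following property. Let $e$ be a unit vector, normal to $P$ if $B_{3\rho}(x)$ meets $P$. If
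\[
\|\bV\|\bigl(\{|\nabla_S(e\cdot x)|\ge\kappa_1/4\}\cap B_{3\rho}(x)\bigr)\le\eps_2\rho^7,
\]
then $r_\infty(x)\ge\rho$. In particular, $Z\setminus P$ is contained in the singular set of $S$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The rescaled measures $\ell_k^{-5}|D^2u_k|^2dx$ converge to a Radon measure. By Proposition~\ref{prop:smallhess}, it gives mass at least $\eps_1\rho^5$ to $\overline B_{L_1\rho}(x)$ for all $x\in Z$ and $\rho>0$. This bounds $\cH^5(Z)$ locally. Outside $Z$, Lemma~\ref{lem:sheets} shows that limits of sheets are minimal graphs with Lipschitz tangent planes. They are ordered, so any two are disjoint or coincide.

(b) Let $(x,e)\in\widehat P$. By Lemma~\ref{lem:nofat}, $|e|=1$. Let $x'\in x+e^\perp$, and let $t$ be the direction of $x'-x$. Consider the points in a $\delta$-neighborhood of $(x,e)$. By \eqref{eq:slice} with $\delta'=2\delta$, and by \eqref{eq:hyp}, all but a bounded mass of them lie on long $t$-curves. Sliding along these curves is injective, changes the measure by a bounded factor, and carries these points into an $O(\delta)$-neighborhood of $(x',e)$. So $(x',e)\in\widehat P$.

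Thus $P$ is a union of hyperplanes, tangent to the lamination outside $Z$. Two non-parallel ones would meet in a $6$-plane, which is not contained in $Z$. So they are parallel, and $\widehat P$ involves only their common normal.

(c) We first show that, away from $\widehat P$, no mass concentrates on $Z$. Let $\phi\ge0$ be smooth and supported in a small neighborhood of a point $(x,e)\notin\widehat P$, with $|e|=1$. For $y\in e^\perp$, let $\mathsf n_k(y)$ be the integral of $\phi(\cdot/\ell_k,\nabla u_k)\,\partial_eu_k$ over the line $\ell_ky+\R e$. For unit $t\perp e$, the field $(\partial_eu_k)t-(\partial_tu_k)e$ is divergence free and tangent to $\partial\Omega_k$. Integration by parts and Cauchy--Schwarz therefore give
\[
\int|\nabla\mathsf n_k|\,dy\le C_\phi\,\ell_k^{-7}\int_{\{\phi(\cdot/\ell_k,\nabla u_k)>0\}}\bigl(1+\ell_k|D^2u_k|\bigr)\,dx=O(1).
\]
So $\mathsf n_k$ is bounded in $L^{7/6}$, and hence equi-integrable. The projection of a compact part of $Z$ onto $e^\perp$ is a compact null set, and the claim follows.

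Outside $P\cup Z$, locally finitely many sheets converge smoothly. So $\bV$ is integral, and $S$ is smooth and embedded outside $Z$. Stationarity follows from $\Div\mathbb T=0$, $\mathbb TN=0$ and Lemma~\ref{lem:nofat}. Passing to the limit in \eqref{eq:stab}, with test functions constant in the normal direction near $S$, gives stability. Theorem~\ref{thm:wic} now applies. The bound on $\int|A|^2$ follows from \eqref{eq:hyp} and Fatou's lemma.

(d) Consider the part of $\sigma_k$ over $\overline B_{2\rho}(x)$ where $F_e\ge\kappa_1/2$. It stays away from $\widehat P$, so it does not concentrate on $Z$. By (a) and (b), it vanishes near each point of $P\setminus Z$ for large $k$. Elsewhere the convergence is smooth. Hence its mass is at most $2\eps_2\rho^7$ for large $k$, and Proposition~\ref{prop:epsreg} gives $r_\infty(x)\ge\rho$. If $x\notin P$ is not a singular point of $S$, the hypothesis holds for some $e$ and all small $\rho$.
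\end{proof}

\subsection{Asymptotically cylindrical solutions}
Both main theorems rest on the following statement.

\begin{thm}\label{thm:cyl}
Let $u_k$ be global classical stable solutions in $\R^8$ such that $\partial_8u_k\to0$ in $L^1_{\rm loc}(\R^8)$. Then $r_{u_k}(0)\to\infty$.
\end{thm}

\begin{proof}
Otherwise we may assume that $r_{u_k}(0)$ is bounded. For each large integer $\ell$, choose $k$ so large that the integral of $|\partial_8u_k|$ over $B_{R_\ell+\ell^2}$ is at most $1/\ell$. Translate this solution so that the center given by Proposition~\ref{prop:selection} is the origin. After relabeling, we have a sequence satisfying \eqref{eq:hyp}, and $\int_{B_{\ell_k^2}}|\partial_8u_k|\to0$.

Apply Proposition~\ref{prop:limit}. The $x_8$-direction is tangent to the lamination, and hence to $P$ and to $S$. Being stationary, $\bV$ is then invariant under $x_8$-translations. Its singular set is discrete and invariant, so it is empty. Thus $S=S'\times\R$ and $P=P'\times\R$, where $S'$ is a smooth, stable, properly embedded minimal hypersurface of $\R^7\setminus P'$. By (d), $Z\subset P$.

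Suppose that $P\ne\varnothing$. Almost every section $Z'=Z\cap\{x_8=\text{const}\}$ has $\cH^5(Z')=0$. By (a) and (b), the tilt of $S'$ relative to $P'$ is $O(\dist(\cdot,P'))$ near each point of $P'\setminus Z'$. So Proposition~\ref{prop:planes} applies to $S'$. It shows that the hypothesis of (d) holds at every point of $P$, for small $\rho$. In all cases, therefore, $Z=\varnothing$.

The lamination is now defined in all of $\R^8$, so its leaves are complete. A leaf that meets $P$ lies in one of the hyperplanes of $P$, because the tangent planes are Lipschitz. Hence the components of $S$ are entire leaves, and those of $S'$ are complete. By Theorem~\ref{thm:bernstein} they are hyperplanes. They are disjoint from each other and from $P'$, so all these hyperplanes are parallel. Now (d) applies at the origin for every $\rho$, which contradicts $r_\infty(0)<\infty$.
\end{proof}

\subsection{End of the proof}

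\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Extend $u$ to $\R^8$ as a function independent of the new variables. It remains stable. Theorem~\ref{thm:cyl}, applied to the constant sequence, gives $r\equiv\infty$. So $D^2u\equiv0$ in $\Omega$, by Lemma~\ref{lem:sheets}. Each component of $\Omega$ is then a slab of width two, and disjoint slabs are parallel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
After adding and relabeling variables, we may assume $n=8$. Let $\mathbf e$ be the direction of the $x_8$-axis. The harmonic function $\partial_8u$ satisfies $\partial_N\partial_8u=H\partial_8u$, and is positive on $\oO$ by Hopf's lemma. Hence $u$ is stable.

\smallskip\noindent\emph{Step 1: An area bound for each component.}
The translates $u^t=u(\cdot+t\mathbf e)$ increase to a limit $\bar u$ as $t\to\infty$, and $\partial_8u^t\to0$ in $L^1_{\rm loc}$. By Theorem~\ref{thm:cyl}, $r(t\mathbf e)\to\infty$. By Lemma~\ref{lem:sheets}, the sheets of $u^t$ converge to parallel slabs of width two, across each of which $\bar u$ passes affinely between $-1$ and $1$.

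Let $\Omega_0$ be a component of $\Omega$. Since $\bar u\ge u$, it lies in one component of $\{\bar u>-1\}$. That component is invariant under $x_8$-translations and contains at most two of the slabs. Hence $\limsup_{t\to\infty}|\Omega_0\cap B_R(t\mathbf e)|\le CR^7$.

We now argue as in \cite{AC00}. Let $\eta$ be a cutoff between $B_R$ and $B_{2R}$, and let $\eta^t=\eta(\cdot-t\mathbf e)$. The properties of $\mathbb T$ give
\[
\frac d{dt}\int_{\Omega_0}w\eta^t=-\int_{\Omega_0}\partial_8u\,\nabla u\cdot\nabla\eta^t .
\]
By monotonicity, the integral over $t>0$ of the absolute value of the right-hand side is at most $2\int|\nabla\eta|\le CR^7$. Therefore $|\Omega_0\cap B_R|\le CR^7$ for all $R$.

\smallskip\noindent\emph{Step 2: The blow-down.}
Replace $\Omega$ by $\Omega_0$, and suppose that its flatness radius is finite. By Step~1 and \eqref{eq:stab}, the constant sequence satisfies \eqref{eq:hyp} for any $\ell_k\to\infty$, and $P=\varnothing$. By \eqref{eq:monot}, $R^{-7}\int_{B_R}w$ is nondecreasing, and it is bounded. So the varifold of Proposition~\ref{prop:limit} has constant density ratios at the origin, and is a cone. Its singular set is discrete, so $S\setminus\{0\}$ is smooth and $Z\subset\{0\}$.

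The sheets converge smoothly outside the origin, and $\partial_8u>0$ on them. Hence $|\bn_8|$ is a smooth solution of $\Delta|\bn_8|+|A|^2|\bn_8|=0$ on each component of the link of $S$. If it is positive, integration gives $A=0$. Otherwise it vanishes identically, and the corresponding cone is invariant under $x_8$-translations. That cone is smooth at $\mathbf e$, hence at the origin, and so is flat as well. Thus $S$ is a union of hyperplanes through the origin. Being embedded outside the origin, it is a single hyperplane. Proposition~\ref{prop:limit}(d) gives $r_\infty(0)=\infty$, a contradiction.

So every component of $\Omega$ is a slab on which $u$ is affine. Since $\partial_8u>0$ in $\Omega$, there is only one.
\end{proof}

\end{document}
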